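\documentclass[reqno]{amsart}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{Introthm}{Theorem}
\renewcommand{\theIntrothm}{\Alph{Introthm}}
\newtheorem{Introcor}[Introthm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DPic}{\mathcal{D}Pic}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ev}{ev}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
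\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\title[Calabi--Yau categories of closed surfaces]{Autoequivalences and stability conditions of Calabi--Yau categories of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haiden attached a $3$-Calabi--Yau category to a closed surface of genus $g\geq2$ and embedded a space of holomorphic quadratic differentials with simple zeros into its stability manifold. We prove that this embedding is onto and that the spherical objects are the simple arcs between distinct zeros. Modulo the autoequivalences which fix all spherical objects, the autoequivalence group is the graded mapping class group. The stability manifold is connected if and only if $g\geq3$, and it is simply connected if $g\geq5$. In this range we obtain the analogue of Bridgeland's conjecture on K3 surfaces. Our main tool is a lifting theorem: every object without negative self-extensions comes from the wrapped Fukaya category of the punctured surface.
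\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent Autoequivalence groups of triangulated categories are usually computed by finding a geometric object on which they act. For Fukaya categories of surfaces this object is the surface itself. Opper \cite{Opp} showed that in characteristic zero the derived Picard group of a (partially) wrapped Fukaya category is a split extension of the graded mapping class group, and closed surfaces are treated in \cite{AS,WZ}. These results go back to the theorem of Haiden--Katzarkov--Kontsevich \cite{HKK} that the objects of a wrapped Fukaya category of a surface are curves.

In higher dimensions there is no such classification, and the expected substitute is the space of stability conditions \cite{Br1}. The model is Bridgeland's conjecture for K3 surfaces \cite{Br2}. It predicts that a distinguished component of this space is simply connected and preserved by all autoequivalences, so that the autoequivalence group is described by the fundamental group of a moduli space. Theorems of this kind are proved in \cite{IUU,BB}.\medskip

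\noindent Surfaces also give rise to categories of Calabi--Yau dimension three. Bridgeland--Smith \cite{BS} identified a component of the stability manifold of the category of a triangulated surface, modulo symmetries, with a space of meromorphic quadratic differentials. Smith \cite{Smi} realised such categories inside Fukaya categories of threefolds. The distinguished component, its spherical objects and its symmetries were studied further in \cite{Qiu,KQ,CHQ}. The holomorphic differentials of Teichm\"uller theory require a different construction, due to Haiden \cite{Hai}, and his categories are the subject of this article.

Throughout, $S$ is a closed oriented surface of genus $g\geq2$ and $\Delta\subset S$ is a set of $d=4g-4$ points. We fix a line field $\nu$ on $S\setminus\Delta$, namely the horizontal foliation of a holomorphic quadratic differential with simple zeros at $\Delta$. Haiden's category $\cC=\cC_{g,0}$ is a proper $3$-Calabi--Yau category, which we take over $\bC$. He identified a space $\cQ$ of marked quadratic differentials with a union of components of $\Stab(\cC)$. This does not restrict the other components, the spherical objects or the autoequivalences of $\cC$, and to our knowledge these have not been determined before.

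We write $\Aut(\cC)$ for the group of $\bC$-linear exact autoequivalences up to isomorphism, and $\DPic(\cC)$ for the derived Picard group of the $A_\infty$-enhancement.

\begin{Introthm}[Theorem \ref{thm:geometrisation}]\label{A}
Let $G$ be $\Aut(\cC)$ or $\DPic(\cC)$, and let $G^0\subseteq G$ be the subgroup which fixes every spherical object up to isomorphism. There is an exact sequence
\[
1\longrightarrow G^0\longrightarrow G\longrightarrow\MCG_{\gr}(S,\Delta,\nu)\longrightarrow1,
\]
and $G^0$ acts trivially on $\Stab(\cC)$. In particular, $G$ surjects onto the mapping class group of $S$.
\end{Introthm}

\noindent Here $\MCG_{\gr}(S,\Delta,\nu)$ is the graded mapping class group, a central extension by $\bZ$ of the stabiliser of $\nu$ in the mapping class group of $(S,\Delta)$. Its action on spherical objects is explained by our second result.

\begin{Introthm}[Theorem \ref{thm:spherical}]\label{B}
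The isomorphism classes of spherical objects of $\cC$ are in bijection with the graded simple arcs which join two distinct points of $\Delta$.
\end{Introthm}

\noindent The third result describes the whole stability manifold.

\begin{Introthm}[Theorems \ref{thm:stab}, \ref{thm:connected} and \ref{thm:simply}]\label{C}
Every locally finite stability condition on $\cC$ comes from a quadratic differential, so that $\Stab(\cC)=\cQ$. This space has infinitely many components if $g=2$. It is connected if $g\geq3$ and simply connected if $g\geq5$.
\end{Introthm}

\noindent Let $Q_g$ be the moduli orbifold of pairs consisting of a Riemann surface of genus $g$ and a holomorphic quadratic differential with simple zeros. This is the principal stratum of Teichm\"uller dynamics. The analogue of Bridgeland's conjecture takes the following form.

\begin{Introcor}\label{D}
The quotient of $\Stab(\cC)$ by $G/G^0$ is $Q_g$. If $g\geq5$, then $\Stab(\cC)$ is the universal cover of $Q_g$ and $G/G^0\cong\pi_1^{\mathrm{orb}}(Q_g)$.
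\end{Introcor}

\noindent The proofs compare $\cC$ with the wrapped Fukaya category $\cW$ of $S\setminus\Delta$. Haiden used a functor $F\colon\cW\to\cC$ to transport stability conditions from $\cW$ to $\cC$. We go in the other direction.

\begin{Introthm}[Theorem \ref{thm:lifting}]\label{E}
The functor $F$ induces a bijection between the isomorphism classes of objects without negative self-extensions in $\cW$ and in $\cC$.
\end{Introthm}

\noindent The idea that vanishing of extensions allows one to lift an object is familiar from Rickard's work on tilting complexes \cite{Ric}. The new difficulty is that the obstructions are not self-extensions of $X$. They lie in $\Hom^{<0}(X,\eps X)$ for an involution $\eps$ of $\cC$. We remove the twist by playing the two triangles of Haiden's adjunction against the classification of objects in $\cW$.

By Theorem \ref{E}, the stable objects of any stability condition are curves. We show that a maximal family of disjoint stable arcs is a triangulation and that the central charge turns it into a flat surface. For Fukaya categories of fully stopped surfaces, Takeda \cite{Tak} showed by a different method that all stability conditions are geometric.

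Theorem \ref{A} follows the pattern of the geometrisation homomorphism in \cite{Opp}, with spherical objects in the role of arcs. The topology of $\cQ$ reduces to that of discriminant complements of curves. Here we build on ideas of Dolgachev--Libgober \cite{DL} and Shimada \cite{Shi}, who treat a general line bundle on a fixed curve. Related monodromy results for strata are due to Walker \cite{Wal}.

Three questions remain open. We do not compute $G^0$, which contains the rescalings by $H^1(S,\bC^\times)$. We do not decide whether $\Stab(\cC)$ is simply connected for $g=3,4$. Finally, we do not treat Haiden's categories with simple poles.

\subsection*{Structure of the paper}
Section \ref{sec:reminder} collects what we use from \cite{HKK,Hai}. Theorem \ref{E} is proved in Section \ref{sec:lifting} and Theorem \ref{B} in Section \ref{sec:spherical}. Section \ref{sec:flat} constructs a flat surface from a stability condition. Section \ref{sec:geometrisation} proves Theorem \ref{A}, and Section \ref{sec:topology} completes the proofs of Theorem \ref{C} and Corollary \ref{D}.

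\section{Reminder on wrapped Fukaya categories and Haiden's categories}\label{sec:reminder}

\noindent We write $\Hom^k(X,Y)=\Hom(X,Y[k])$, and $\Hom^\bullet$ for the direct sum over all $k$.

\subsection{Curves and morphisms}
Remove small open discs around the points of $\Delta$. The result is a graded marked surface $\Sigma$ with fully marked boundary, and we pass freely between its boundary circles and the points of $\Delta$. Let $\cW$ be the homotopy category of its Fukaya category \cite[Section 3]{HKK}. It consists of the twisted complexes over the $A_\infty$-category $\cF(\Gamma)$ of any system of arcs $\Gamma$ which cuts $\Sigma$ into polygons.

An \textbf{arc} is a non-trivial homotopy class of paths with ends in $\Delta$. It is \textbf{closed} if its two end points agree. Two arcs \textbf{cross} if all their representatives meet away from $\Delta$, and an arc is \textbf{simple} if it has a representative with embedded interior. A \textbf{flow} is a non-constant path in $\partial\Sigma$, following its orientation, from an end of one arc to an end of another. Flows between graded arcs have degrees, which add under concatenation. A full turn around a point of $\Delta$ has degree $3$. The degrees of the corners of a $k$-gon add up to $k-2$.

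\begin{thm}[{\cite[Theorem 4.3]{HKK}}]\label{thm:HKK}
Every object of $\cW$ is a finite direct sum of indecomposables. Their isomorphism classes correspond bijectively to graded arcs and to graded closed curves with an indecomposable local system.
\end{thm}

\noindent We identify a graded arc with its object and call the objects of the second kind \textbf{bands}. A band $W$ is supported on a compact curve, so $\Hom^\bullet(Y,W)$ is finite-dimensional for all $Y$; see \cite[Appendix]{Boc} and \cite[Section 12.1]{Opp}. The self-extension of its local system shows that $\Hom^1(W,W)\neq0$.

The following description of morphisms is well known. We include the argument since we use the universal cover again later.

\begin{prp}\label{prp:homs}
Let $a,b$ be graded arcs in minimal position.
\begin{enumerate}
\item The space $\Hom^\bullet(a,b)$ has a homogeneous basis consisting of the flows from $a$ to $b$, one element for each crossing, and the identity if $b$ is a shift of $a$. The elements from $a$ to $b$ and from $b$ to $a$ of one crossing have degrees adding up to $1$. A self-crossing contributes two such elements.
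\item The finite-dimensional spans $I(a,b)$ of the crossing elements form an ideal. Modulo this ideal, the composite of two flows is a non-zero multiple of their concatenation if that is defined, and is zero otherwise.
\item The cone of a flow from $a$ to $b$ is the arc obtained by joining $a$ and $b$ along it.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\Gamma$ be a triangulation and lift it to the universal cover of $\Sigma$. We call the boundary components of the cover \emph{cusps} and the arcs between them \emph{chords}. Any finite set of chords lies in a finite triangulated polygon. The category of this polygon is the derived category of a quiver of type $A$, and its indecomposables are the graded chords.

The space $\Hom^\bullet$ between two chords is one-dimensional if they agree, if they cross, or if there is a flow from the first to the second. It is zero otherwise. Statement (3) and the claim on degrees hold in the polygon.

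For a cusp $p$, let $s$ be the side of the polygon which comes first among the chords at $p$, and put $\ev_p=\Hom^\bullet(s,-)$. This functor is one-dimensional on the chords ending at $p$ and zero on all other chords, and it inverts the flows at $p$. So the crossing elements are the morphisms killed by all $\ev_p$.

Discs lift to the cover. Hence the projection induces an exact functor $\pi_*$ to $\cW$ with
\[
\Hom^\bullet(\pi_*Y,\pi_*Y')=\bigoplus_{\gamma\in\pi_1(\Sigma)}\Hom^\bullet(Y,\gamma Y'),
\]
compatibly with composition. All claims follow.
\end{proof}

\noindent In particular, $\Hom^k(Y,Y')=0$ for $k\ll0$ and any two objects $Y,Y'$ of $\cW$.

\begin{lem}\label{lem:filling}
A finite set $\cE$ of pairwise non-crossing simple arcs which split-generates $\cW$ cuts $\Sigma$ into polygons.
\end{lem}

\begin{proof}
Let $\widetilde\cE$ be the graph whose vertices are all cusps and whose edges are the lifts of the arcs in $\cE$. Pull-back of modules to the cover sends an arc to the direct sum of its lifts. So every chord $c$ lies in the localising subcategory generated by the edges of $\widetilde\cE$. As $c$ is compact, it lies in the thick subcategory generated by finitely many of them.

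Edges in different components of $\widetilde\cE$ are orthogonal. Since $c$ is indecomposable, it is generated by the edges of one component. The functors $\ev_p$ show that both cusps of $c$ belong to this component. Thus $\widetilde\cE$ is connected. This means that $\partial\Sigma\cup\cE$ is connected and carries the fundamental group of $\Sigma$, so its complementary regions are discs.
\end{proof}

\subsection{The Calabi--Yau category}
Haiden deforms $\cF(\Gamma)$ to a curved $A_\infty$-category by counting discs which cover points of $\Delta$. The deformation parameter $t$ has degree $-1$. It is odd for the additional $\bZ/2$-grading given by orientations of $\nu$. It is therefore central only up to the involution $\eps$ which changes the sign of all odd morphisms. On $\cW$, the functor $\eps$ is the tensor product with the orientation local system of $\nu$.

The category $\cC$ consists of the $t$-torsion twisted complexes over this deformation. Setting $t=0$ defines a functor $L\colon\cC\to\cW$. In the other direction, $FY$ is the cone of $t$ on a lift of $Y$, corrected by the curvature. We use the following properties of this construction.

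\begin{prp}[{\cite[Sections 2.3 and 3]{Hai}}]\label{prp:Haiden}
The spaces $\Hom^\bullet(X,X')$ in $\cC$ are finite-dimensional, and $\Hom^k(X,X')$ is dual to $\Hom^{3-k}(X',X)$. The exact functor $F\colon\cW\to\cC$ is right adjoint to $L$, both commute with $\eps$, and the image of $F$ generates $\cC$. The unit and the counit fit into exact triangles
\begin{equation}\label{eq:triangles}
\eps X[1]\xrightarrow{\ t\ }X\longrightarrow FLX\longrightarrow\eps X[2],
\qquad
\eps Y[2]\longrightarrow LFY\longrightarrow Y\longrightarrow\eps Y[3].
\end{equation}
\end{prp}

\noindent The group $\MCG_{\gr}=\MCG_{\gr}(S,\Delta,\nu)$ consists of the isotopy classes of orientation preserving diffeomorphisms $f$ of $(S,\Delta)$, together with a homotopy class of paths from $f^*\nu$ to $\nu$. Each $f\in\MCG_{\gr}$ gives an element $\Phi_f\in\DPic(\cC)$ with
\begin{equation}\label{eq:action}
\Phi_f(FY)\cong F(fY)\qquad\text{for all }Y\in\cW.
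\end{equation}
Indeed, $f$ identifies the deformations built from $\Gamma$ and from $f(\Gamma)$. An inclusion of arc systems is a full inclusion of the deformed categories, and it induces an equivalence on torsion objects because these are generated by the image of $F$. Any two arc systems are related by a chain of inclusions, as in \cite[Section 3]{HKK}.

\subsection{Quadratic differentials}
A point of $\cQ$ is an isotopy class of triples: a complex structure on $S$, a holomorphic quadratic differential with simple zeros exactly at $\Delta$, and a homotopy from its horizontal foliation to $\nu$. We denote by $\Stab(\cC)$ the space of locally finite stability conditions \cite{Br1}.

\begin{thm}[{\cite[Section 5]{HKK}, \cite[Section 4]{Hai}}]\label{thm:geometric}
Each $q\in\cQ$ defines a stability condition $\sigma_q$ on $\cW$. Its stable objects are the graded saddle connections and the graded closed geodesics with a local system of rank one. Their phases and central charges are their directions and periods.

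The images of the semistable objects under $F$ are the semistable objects of a stability condition on $\cC$, with the same phases and central charges, which we also call $\sigma_q$. The map $q\mapsto\sigma_q$ identifies $\cQ$ with a union of components of $\Stab(\cC)$.
\end{thm}

\section{Lifting objects to the wrapped Fukaya category}\label{sec:lifting}

\noindent We prove Theorem \ref{E}. The geometry of the surface enters only through the first lemma and through the existence of one stability condition.

\begin{lem}\label{lem:eps}
Every $Y\in\cW$ satisfies $\eps Y\cong Y$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:HKK} it suffices to show that $\nu$ is orientable along every graded curve. This is clear for arcs. A graded closed curve has winding number zero, so $\nu$ is homotopic along it to its tangent line field, which is orientable.
\end{proof}

\noindent Apply $\Hom(X,-)$ to the first triangle in \eqref{eq:triangles} for $X'$. By adjunction we get an exact sequence
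\begin{equation}\label{eq:lesC}
\Hom^k(X,X')\to\Hom^k(LX,LX')\to\Hom^{k+2}(X,\eps X')\to\Hom^{k+1}(X,X').
\end{equation}
Fix an isomorphism $\eps Y\cong Y$. The last map in the second triangle becomes an element $z_Y\in\Hom^3(Y,Y)$, and we write $z$ for precomposition with it. We get an exact sequence, natural in $Y'$,
\begin{equation}\label{eq:lesW}
\Hom^{k-3}(Y,Y')\xrightarrow{z}\Hom^k(Y,Y')\xrightarrow{F}\Hom^k(FY,FY')\xrightarrow{\partial}\Hom^{k-2}(Y,Y')\xrightarrow{z}\cdots.
\end{equation}

\begin{lem}\label{lem:twist}
Let $X,X'\in\cC$ and $c\in\bZ$. If $\Hom^k(X,X')=0$ for all $k<c$, then $\Hom^k(X,\eps X')=0$ for all $k<c$.
\end{lem}

\begin{proof}
We may assume that $\Hom^\bullet(X,X'\oplus\eps X')\neq0$. Let $m$ be its lowest non-zero degree. The sequences \eqref{eq:lesC} for $X'$ and for $\eps X'$, with $k=m-2$, give
\[
\Hom^m(X,\eps X')\cong\Hom^{m-2}(LX,LX'),\qquad
\Hom^m(X,X')\cong\Hom^{m-2}(LX,\eps LX').
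\]
The right hand sides are isomorphic by Lemma \ref{lem:eps}. So both left hand sides are non-zero, and $m\geq c$.
\end{proof}

\begin{lem}\label{lem:compare}
Let $Y,Y'\in\cW$ and $c\in\bZ$. Then $\Hom^k(Y,Y')=0$ for all $k<c$ if and only if $\Hom^k(FY,FY')=0$ for all $k<c$. In this case $F$ is bijective on $\Hom^k(Y,Y')$ for $k\leq c+1$. In particular, $F$ reflects zero objects and isomorphisms.
\end{lem}

\begin{proof}
If the groups in $\cC$ vanish, then so do those in $\cW$, by \eqref{eq:lesW} and induction on $k$ starting from $k\ll0$. The other claims can be read off from \eqref{eq:lesW}.
\end{proof}

\begin{thm}\label{thm:lifting}
Let $X\in\cC$ satisfy $\Hom^k(X,X)=0$ for $k<0$. Then $X\cong FY$ for an object $Y\in\cW$, which is unique up to isomorphism. Moreover, $\Hom^k(Y,Y)\cong\Hom^k(X,X)$ for $k\leq1$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:twist}, there are no morphisms of negative degree between any two of the objects $X$ and $\eps X$. Put $X_j=\eps^jX[3j-1]$ for $j\geq1$. Then $t$ vanishes on $X$ and on each $X_j$. Hence the units split, and
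\[
FLX\cong X\oplus X_1,\qquad FLX_j\cong X_j\oplus\eps X_j[2].
\]

We construct objects $Y_j\in\cW$ with $FY_j\cong X\oplus X_j$, starting with $Y_1=LX$. Given $Y_j$, the inclusion $X_j\to FY_j$ is adjoint to a map $LX_j\to Y_j$. Let $Y_{j+1}$ be its cone. Then $FY_{j+1}$ is the cone of a map
\[
X_j\oplus\eps X_j[2]\longrightarrow X\oplus X_j
\]
which restricts to the inclusion on $X_j$. It is therefore the cone of a map $\eps X_j[2]\to X$. This map has negative degree as a map from $\eps^{j+1}X$, so it vanishes. Thus $FY_{j+1}\cong X\oplus\eps X_j[3]=X\oplus X_{j+1}$.

Choose $q\in\cQ$. By Theorem \ref{thm:geometric}, $F$ is exact for the bounded t-structures defined by $\sigma_q$. Choose $m$ with $X\in\cC^{\geq m}$ and then $j$ with $X_j\in\cC^{<m}$. The object $Y=\tau_{\geq m}Y_j$ satisfies
\[
FY\cong\tau_{\geq m}(X\oplus X_j)\cong X.
\]
The remaining claims follow from Lemma \ref{lem:compare} with $c=0$.
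\end{proof}

\noindent Together with Lemma \ref{lem:compare}, this proves Theorem \ref{E}.

\section{Spherical objects}\label{sec:spherical}

\noindent An object $X\in\cC$ is \textbf{spherical} if $\Hom^\bullet(X,X)\cong\bC\oplus\bC[-3]$. Let $\cS$ be the set of simple arcs which are not closed. For a graded arc $a$ we write $X_a=Fa$.

\subsection{Classification}
We first show that the operator $z$ detects crossings.

\begin{lem}\label{lem:z}
Let $a$ be a graded simple arc. If $a$ is closed, assume that its only endomorphisms of degree $\leq0$ are the scalars. Let $c_1,c_2$ be the full turns at the two ends of $a$.
\begin{enumerate}
\item We have $z_a=\alpha_1c_1+\alpha_2c_2$ with $\alpha_1\alpha_2\neq0$.
\item For every arc $b$, the operator $z$ is injective on $\Hom^\bullet(a,b)/I(a,b)$. It is injective on $\Hom^\bullet(a,b)$ if and only if $a$ and $b$ do not cross.
\item For a band $W$, it is injective on $\Hom^\bullet(a,W)$ if and only if this space is zero.
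\end{enumerate}
\end{lem}

\begin{proof}
If $a$ is closed, the shortest flows between its two ends have positive degrees with sum $3$, so these degrees are $1$ and $2$. In either case, $\Hom^3(a,a)$ is spanned by $c_1$ and $c_2$. If $\alpha_i=0$, then the flows starting at the $i$-th end are linearly independent modulo the image of $z$. By \eqref{eq:lesW}, this contradicts the finite-dimensionality of $\Hom^\bullet(X_a,X_a)$. This proves (1).

Modulo $I(a,b)$, the operator $z$ sends the identity to $z_a$ and each flow to a non-zero multiple of the flow which is longer by one turn. So it is injective on the quotient. An operator of positive degree on a non-zero finite-dimensional graded space has a kernel. Applied to $I(a,b)$ and to $\Hom^\bullet(a,W)$, this gives (2) and (3).
\end{proof}

\begin{thm}\label{thm:spherical}
The map $a\mapsto X_a$ is a bijection from the graded arcs in $\cS$ to the isomorphism classes of spherical objects of $\cC$.
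\end{thm}

\begin{proof}
For $a\in\cS$, the graded endomorphism algebra is $\bC[c_1,c_2]/(c_1c_2)$. By Lemma \ref{lem:z}, $z$ is injective on it, with a cokernel of dimension one in each of the degrees $0$ and $3$. So $X_a$ is spherical by \eqref{eq:lesW}. The map is injective by Theorems \ref{thm:HKK} and \ref{thm:lifting}.

Let $X$ be spherical. By Theorem \ref{thm:lifting}, $X\cong FY$, where the only endomorphisms of $Y$ of degree $\leq1$ are the scalars. So $Y$ is indecomposable and is not a band. It is a simple arc, because a self-crossing gives a basis element of degree $\leq0$ other than the identity. It is not closed, because otherwise one of the flows between its two ends would have degree $\leq1$.
\end{proof}

\subsection{Triangles of arcs}
A \textbf{triangle} is a triple $(a,b,c)$ of arcs in $\cS$ which bound an embedded triangle with no point of $\Delta$ in its interior. We order them so that the corners are flows $a\to b\to c\to a$.

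\begin{lem}\label{lem:triangle}
Let $a,b,c\in\cS$. Then $(a,b,c)$ is a triangle if and only if $\Hom^\bullet(X_a,X_b)$ is one-dimensional and the cone of a generator is a shift of $X_c$. In this case the generator is the image of the corner.
\end{lem}

\begin{proof}
We may assume that $a$ and $b$ are different arcs. Let $s$ be the number of their common end points. By \eqref{eq:lesW} and Lemma \ref{lem:z},
\[
\dim\Hom^\bullet(X_a,X_b)=s+2\dim\ker\big(z|_{I(a,b)}\big).
\]
This equals $1$ if and only if $s=1$ and the arcs do not cross. The generator is then the image of the shortest flow from $a$ to $b$. Now apply Proposition \ref{prp:homs}(3) and Theorem \ref{thm:spherical}.
\end{proof}

\noindent The next lemma is purely topological. It is modelled on Qiu's argument for braid twist groups \cite{Qiu}.

\begin{lem}\label{lem:generation}
Let $\Gamma\subset S$ be an embedded graph with vertex set $\Delta$ and without loops, whose complement is a union of discs. Let $\cS'\subseteq\cS$ contain the edges of $\Gamma$. Suppose that whenever $\cS'$ contains two sides of a triangle, it contains the third. Then $\cS'$ contains the edges of a triangulation of $(S,\Delta)$, and $\cS'=\cS$.
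\end{lem}

\begin{proof}
Delete edges which separate two different regions until a single polygon remains. Label its corners by the corresponding points of $\Delta$. Adjacent labels differ, and at least three labels occur.

If some label occurs only once, draw all diagonals from that corner, one after the other. Otherwise, choose three consecutive corners with distinct labels and cut off the middle one. The remaining polygon has the same set of labels, so we can repeat this step. Every new edge is the third side of a triangle with two sides in $\cS'$. We obtain a triangulation $T$ with edges in $\cS'$.

Now let $a\in\cS$. We use induction on the number of crossings with $T$. If there are none, then $a$ is an edge of $T$. Otherwise the first edge $e$ crossed by $a$ has two distinct end points, both different from the initial point of $a$. So one of them, say $p$, is not an end point of $a$. Let $x$ be the point of $a\cap e$ nearest to $p$. Cut $a$ at $x$ and join both halves to $p$ along $e$. This gives two arcs in $\cS$ with fewer crossings, and they form a triangle with $a$.
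\end{proof}

\noindent Such graphs exist. For example, glue opposite sides of a $(4g+2)$-gon, which gives two vertices, and attach the other points by pendant edges. In particular, $(S,\Delta)$ has a triangulation with all edges in $\cS$.

\section{From stability conditions to flat surfaces}\label{sec:flat}

\noindent Throughout this section, $\sigma$ is a locally finite stability condition on $\cC$ with central charge $Z$. Our goal is the following.

\begin{thm}\label{thm:stab}
There is a point $q\in\cQ$ with $\sigma=\sigma_q$.
\end{thm}

\subsection{Stable curves}
We call $Y\in\cW$ \textbf{stable} of phase $\phi(Y)$ if $FY$ is $\sigma$-stable of this phase, and we put $Z(Y)=Z(FY)$. The \textbf{angle} of a morphism of degree $k$ from a stable object $Y$ to a stable object $Y'$ is $\phi(Y')+k-\phi(Y)$. Angles add under composition.

\begin{lem}\label{lem:stable}
\begin{enumerate}
\item Every $Y\in\cW$ has a filtration $0=Y_0\to Y_1\to\dots\to Y_r=Y$ whose cones $A_1,\dots,A_r$ are stable, with non-increasing phases. If $Y\neq0$, the maps $A_1\to Y$ and $Y\to A_r$ are non-zero.
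\item A non-zero homogeneous morphism between stable objects is invertible or has positive angle.
\item A stable object is a band or a simple arc to which Lemma \ref{lem:z} applies.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Refine the Harder--Narasimhan filtration of $FY$ to one with stable factors, and let $FY\to X$ be the map to the last factor. By Theorem \ref{thm:lifting}, $X\cong FA$. There are no maps of negative degree from $FY$ to $X$, so by Lemma \ref{lem:compare} the map lifts to $Y\to A$. Continue with its cocone. The two maps in the statement are non-zero because their images under $F$ are.

(2) Let $Y,Y'$ be stable with $\phi(Y)\geq\phi(Y')$. By Lemma \ref{lem:compare}, $F$ is bijective on $\Hom(Y,Y')$. Every non-zero map $FY\to FY'$ is invertible, and $F$ reflects isomorphisms.

(3) By the proof of (2), the only endomorphisms of degree $\leq0$ of a stable object are the scalars. Now use Theorem \ref{thm:HKK} and Proposition \ref{prp:homs}(1).
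\end{proof}

\noindent We call the $A_j$ the \textbf{stable factors} of $Y$. On a flat surface, pulling a curve tight creates no new crossings with a geodesic. The key step is the same statement for $\sigma$.

\begin{prp}\label{prp:convex}
Let $E$ be a stable arc and $Y$ an arc which does not cross $E$. Then each stable factor $A$ of $Y$ is an arc which does not cross $E$, or a band with $\Hom^\bullet(E,A)=0=\Hom^\bullet(A,E)$.
\end{prp}

\begin{proof}
By Lemma \ref{lem:z}, $z$ is injective on $\Hom^\bullet(E,Y)$. We claim that it is injective on $\Hom^\bullet(E,A)$, where $A=A_j$. Suppose not. Then $A$ is not a shift of $E$. After shifting $E$, the sequence \eqref{eq:lesW} gives an element $\xi\in\Hom^2(FE,FA)$ with $\partial\xi\neq0$ in $\Hom(E,A)$. By duality, $\Hom(FA,FE[1])\neq0$. Hence
\[
\phi(E)<\phi(A)<\phi(E)+1.
\]

The obstruction to lifting $\xi$ to $\Hom^2(FE,FY_j)$ lies in
\[
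\Hom^3(FE,FY_{j-1})\cong\Hom(FY_{j-1},FE)^\vee.
\]
This space is zero, as all factors of $Y_{j-1}$ have phase greater than $\phi(E)$. Let $\widetilde\xi$ be a lift. Then $x=\partial\widetilde\xi\in\Hom(E,Y_j)$ is killed by $z$, and it is non-zero because it maps to $\partial\xi$.

Let $R$ be the cone of $Y_j\to Y$. The factors of $R[-1]$ have phase at most $\phi(A)-1<\phi(E)$, so $\Hom(E,R[-1])=0$. Therefore $x$ has non-zero image in $\Hom(E,Y)$. This image is killed by $z$, a contradiction. The claim follows.

By Lemma \ref{lem:z}, $A$ is an arc which does not cross $E$, or a band with $\Hom^\bullet(E,A)=0$. In the second case $\Hom^\bullet(FE,FA)=0$. Then $\Hom^\bullet(FA,FE)=0$ by duality, and $\Hom^\bullet(A,E)=0$ by Lemma \ref{lem:compare}.
\end{proof}

\subsection{Stable triangulations}
In sets of arcs we do not distinguish between different gradings of one arc.

\begin{prp}\label{prp:triangulation}
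Every maximal set $\cE$ of pairwise non-crossing stable arcs is a triangulation of $(S,\Delta)$.
\end{prp}

\begin{proof}
\emph{Step 1: $\cE$ cuts $\Sigma$ into polygons.} Extend $\cE$ to a triangulation and let $Y$ be one of its edges. By Proposition \ref{prp:convex} and maximality, each stable factor of $Y$ lies in $\cE$ or is a band orthogonal to $\cE$ on both sides. So $Y$ is the direct sum of an object generated by $\cE$ and an object generated by bands. The arc $Y$ is indecomposable, and $\Hom^\bullet(Y,Y)$ is infinite-dimensional. Hence the second summand is zero. Thus $\cE$ generates $\cW$, and Lemma \ref{lem:filling} applies.

It also follows that no band is orthogonal to $\cE$. So all stable factors of an arc which does not cross $\cE$ lie in $\cE$.

\emph{Step 2: an inequality for small corners.} Consider a polygon with $k\geq4$ sides. Let $A^-\to A\to B\to B^+$ be three consecutive corners, with angles $\theta^-,\theta,\theta^+$. These angles are positive. We claim that
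\begin{equation}\label{eq:corner}
\theta<1\quad\Longrightarrow\quad\theta^-+\theta+\theta^+\leq1.
\end{equation}

Grade $A$ and $B$ so that the middle corner has degree $0$, and let $C$ be its cone. Then $C$ is the diagonal which cuts off this corner. By the triangle $B\to C\to A[1]$, the phases of its factors lie in the interval $[\phi(B),\phi(A)+1]$, which has length $1-\theta<1$. The phase $\psi$ of $Z(C)=Z(B)+Z(A[1])$ lies in the interior of this interval. We use $\psi$ in place of $\phi(C)$ to define the angles of flows to and from $C$. The flows $B\to C$ and $C\to A[1]$ then have the positive angles $\psi-\phi(B)$ and $\phi(A)+1-\psi$.

The first stable factor $E$ of $C$ lies in $\cE$ and has phase at least $\psi$. We have $\Hom(E,C)\neq0$. Since $C\notin\cE$ and $C$ does not cross $E$, there is a flow from $E$ to $C$ of angle at most $0$.

Split this flow at the last end of an arc of $\cE$ which it meets. The first part is constant or has positive angle. So the second part has angle at most $0$. It cannot be $B\to C$, so it is the flow $A^-\to C$ at the other end of $C$. This flow, followed by $C\to A[1]$, is the corner $A^-\to A$. Hence
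\[
\theta^-\leq\phi(A)+1-\psi.
\]
The same argument with the last stable factor and the flows out of $C$ gives $\theta^+\leq\psi-\phi(B)$. Adding $\theta=\phi(B)-\phi(A)$ to these two inequalities proves \eqref{eq:corner}.

\emph{Step 3: all polygons are triangles.} The angles of a $k$-gon add up to the sum of their degrees, which is $k-2$. So some angle is less than $1$. Suppose that $k\geq4$. By \eqref{eq:corner}, both neighbours of such an angle are less than $1$ as well. Hence \eqref{eq:corner} applies at every corner. Summing over the corners gives $3(k-2)\leq k$, a contradiction.
\end{proof}

\subsection{Comparison with the flat surface}
Fix $\cE$ as in Proposition \ref{prp:triangulation}. Each face gives an exact triangle of stable arcs, with positive angles $\theta_1,\theta_2,\theta_3$ of sum $1$. So the central charges of its sides are the sides of a Euclidean triangle with angles $\pi\theta_i$. Gluing these triangles gives a flat metric on $S$ with cone angle $3\pi$ at each point of $\Delta$.

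Declare that each $E\in\cE$ has direction $\pi\phi(E)$. This defines a horizontal foliation, and so a holomorphic quadratic differential with simple zeros at $\Delta$. The corners have the same degrees for this foliation as for $\nu$. The two line fields are therefore homotopic, by a homotopy which matches the gradings of the edges.

We obtain a point $q\in\cQ$ for which $\cE$ is a geodesic triangulation. Its edges have the same phases and central charges for $\sigma$ and for $\sigma_q$. They generate $\cC$, so the two central charges agree.

\begin{lem}\label{lem:saddle}
Every graded saddle connection of $q$ is stable, with the same phase as for $\sigma_q$.
\end{lem}

\begin{proof}
Every saddle connection is an edge of a geodesic triangulation. By Tahar's theorem \cite{Tah}, any two geodesic triangulations of a compact flat surface with vertices at the cone points are related by flips in strictly convex quadrilaterals. So it suffices to show that the assertion passes from the edges of a geodesic triangulation $\cE'$ to the new diagonal $C$ of such a flip.

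Let $D$ be the old diagonal. The arc $C$ is the cone of a corner of the quadrilateral, which has angle less than $1$. As in Step 2 above, the phases of its stable factors lie in an interval of length less than $1$. The phase $\psi$ of $Z(C)$ in this interval is the $\sigma_q$-phase of $C$.

The arcs in $\cE'\setminus\{D\}$ generate $\cW$ and do not cross $C$. By Proposition \ref{prp:convex}, the stable factors of $C$ lie in $\cE'\cup\{C\}$. Suppose that $C$ is not stable. Then its first factor $E$ lies in $\cE'$, with $\phi(E)\geq\psi$ and $\Hom(E,C)\neq0$. This is impossible, because $E$ and $C$ are non-isomorphic $\sigma_q$-stable objects of phases $\phi(E)$ and $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Let $W$ be a graded closed geodesic of $q$, of phase $\psi$, with a local system of rank one. Choose a zero on each boundary component of its maximal cylinder. The saddle connections which join them inside the cylinder form a sequence $(a_k)_{k\in\bZ}$, in which consecutive terms differ by a Dehn twist. Grade and order them so that their phases increase from $\psi-1$ to $\psi$ as $k$ runs from $-\infty$ to $\infty$.

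There are two flows $a_k\to a_{k+1}$ of degree $0$ inside the cylinder, one at each end. The cones of their linear combinations with non-zero coefficients are the bands of rank one on the core curve. So for every $k$ there is a triangle $a_{k+1}\to W\to a_k[1]$. By Lemma \ref{lem:saddle}, the phases of the stable factors of $W$ lie in $[\phi(a_{k+1}),\phi(a_k)+1]$. Letting $k\to\infty$ and $k\to-\infty$ shows that $FW$ is $\sigma$-semistable of phase $\psi$.

By Theorem \ref{thm:geometric} and Lemma \ref{lem:saddle}, every $\sigma_q$-semistable object of $\cC$ is now $\sigma$-semistable of the same phase. Uniqueness of Harder--Narasimhan filtrations gives $\sigma=\sigma_q$.
\end{proof}

\section{The geometrisation homomorphism}\label{sec:geometrisation}

\noindent Let $G$ be $\Aut(\cC)$ or $\DPic(\cC)$. By Theorem \ref{thm:spherical}, it acts on the graded arcs in $\cS$. We show that this action comes from the surface.

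\begin{thm}\label{thm:geometrisation}
For each $\Phi\in G$ there is a unique $\Psi(\Phi)\in\MCG_{\gr}$ with $\Phi(X_a)\cong X_{\Psi(\Phi)(a)}$ for all graded $a\in\cS$. The map $\Psi\colon G\to\MCG_{\gr}$ is a surjective homomorphism with kernel $G^0$. Moreover, $\Phi(\sigma_q)=\sigma_{\Psi(\Phi)q}$ for all $q\in\cQ$.
\end{thm}

\begin{proof}
Write $\Phi(X_a)\cong X_{a'}$. Fix a triangulation $T$ with edges in $\cS$. By Lemma \ref{lem:triangle}, if $(a,b,c)$ is a triangle, then so is $(a',b',c')$.

\emph{Step 1: adjacent faces.} Let $(e,a,b)$ and $(e,c,h)$ be the two faces of $T$ along an edge $e$. We claim that their images lie on opposite sides of $e'$.

The composites $h\to e\to a$ and $b\to e\to c$ of corners are flows at the two ends of $e$, each of at most one full turn. By Lemma \ref{lem:z} and its proof, neither lies in the image of $z$. So both remain non-zero in $\cC$. Applying $\Phi$, we see that both composites $h'\to e'\to a'$ and $b'\to e'\to c'$ are non-zero.

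Suppose that the two image triangles lie on the same side of $e'$. Lift them to the universal cover along one lift of $e'$. If the lifts coincide, both composites consist of consecutive maps in an exact triangle and vanish. If not, then one of the pairs of chords $\{h',a'\}$ and $\{b',c'\}$ is disjoint, and its composite vanishes. This contradiction proves the claim.

\emph{Step 2: the mapping class.} Map each face of $T$ to its image triangle by an orientation preserving homeomorphism which respects the sides. By Step 1, these maps can be chosen to agree on the edges, and they glue to a map $f\colon S\to S$. It satisfies $f^{-1}(\Delta)=\Delta$ and is a local homeomorphism away from $\Delta$. So $f$ is a branched cover. Since $g\geq2$, it has degree one by the Riemann--Hurwitz formula.

The functor $\Phi$ preserves the degrees of all corners. Hence $f$ lifts to an element of $\MCG_{\gr}$ with $f(e)=e'$ for all graded edges $e$ of $T$.

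Consider the set of $a\in\cS$ with $a'=f(a)$ as graded arcs. By Lemma \ref{lem:triangle}, it contains the third side of a triangle whenever it contains the other two. By Lemma \ref{lem:generation}, it is all of $\cS$.

A graded mapping class which fixes all graded edges of $T$ fixes each face with its sides, and is trivial. So $\Psi(\Phi)=f$ is unique, and $\Psi$ is a homomorphism with kernel $G^0$. It is surjective by \eqref{eq:action}.

\emph{Step 3: the action on stability conditions.} By \eqref{eq:action}, $\Phi_f(\sigma_q)=\sigma_{fq}$. So it remains to show that each $\Phi\in G^0$ fixes $\sigma_q$. We first show that $\Phi(X_\ell)\cong X_\ell$ for every closed saddle connection $\ell$ of $q$.

Let $u$ be the end point of $\ell$. The two sides of $\ell$ have angles $\pi$ and $2\pi$ at $u$. The second side can be reached from a zero $p\neq u$ without crossing $\ell$. This is clear if $\ell$ does not separate. If it does, and this side has genus $m$, then by the Gauss--Bonnet formula it contains $4m-3\neq0$ zeros.

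So there are disjoint arcs $a,b\in\cS$ from $u$ to $p$ which bound a triangular region with $\ell$ on this side. Let $k$ be the degree of its corner $a\to b$ at $p$. The corners $\ell\to a$ and $b\to\ell$ have total degree $1-k$, and the flow $\ell\to a\to b\to\ell$ at $u$ has degree $2$. So the shortest flow $a\to b$ at $u$ has degree $k+1$. Hence $\Hom^k(X_a,X_b)$ is one-dimensional, and $X_\ell$ is a shift of the cone of its generator. Thus $\Phi(X_\ell)\cong X_\ell$.

By Theorem \ref{thm:stab}, $\Phi(\sigma_q)=\sigma_{q'}$ for some $q'$. We have shown that $\Phi$ fixes all edges of a geodesic triangulation of $q$. These edges are therefore saddle connections of $q'$, with the same phases and lengths. So $q'=q$.
\end{proof}

\section{The topology of the stability manifold}\label{sec:topology}

\noindent By Theorems \ref{thm:geometric} and \ref{thm:stab}, $\Stab(\cC)=\cQ$. We express its homotopy groups in degrees $0$ and $1$ through the surface braid group $\Br=\Br_d(S)$.

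\subsection{Braids and line fields}
Each $a\in\cS$ has a half twist $\tau_a\in\Br$. These generate a normal subgroup $K$, and $\Br/K$ is the fundamental group $H_1(S,\bZ)$ of the $d$-th symmetric product of $S$.

The homotopy classes of line fields on $S\setminus\Delta$ with the singularities of simple zeros form a torsor under $H^1(S,\bZ)$. The group $\Br$ acts on it by translations. Half twists act trivially, since they are supported in discs. Pushing a zero along a closed curve $c$ changes the winding number of any other curve by its intersection number with $c$, up to a universal sign. So this braid translates by the Poincar\'e dual of $c$.

It follows that $\Br$ acts transitively, and that the stabiliser of $\nu$ is $K$. Transitivity has two consequences. The group $\MCG_{\gr}$ surjects onto the mapping class group of $S$, which completes the proof of Theorem \ref{A}. Also, every point of $Q_g$ admits a marking, so that $\cQ/\MCG_{\gr}=Q_g$.

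Let $\mathcal T_g$ be Teichm\"uller space. Let $U$ be the space of pairs $(C,D)$, where $C\in\mathcal T_g$ and $D$ is a reduced effective divisor of degree $d$ on $C$. Then $\pi_1(U)=\Br$, and the universal cover of $U$ is the Teichm\"uller space of $(S,\Delta)$. Let $P\subset U$ be the locus where $D\in|2K_C|$. It is the complement of a divisor in a projective bundle over $\mathcal T_g$, so it is connected.

On the preimage of $P$ in the universal cover of $U$, the homotopy class of the horizontal foliation is locally constant. Rotating and scaling differentials makes $\cQ$ a principal $\bC$-bundle over the locus where this class is $\nu$. So the monodromy $\mu\colon\pi_1(P)\to\Br$ has image in $K$, and
\begin{equation}\label{eq:monodromy}
\pi_0(\cQ)\cong K/\operatorname{im}\mu,\qquad\pi_1(\cQ)\cong\ker\mu.
\end{equation}

\subsection{Connected components}

\begin{thm}\label{thm:connected}
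The space $\cQ$ is connected if $g\geq3$. It has infinitely many components if $g=2$.
\end{thm}

\begin{proof}
Let $g\geq3$. Then $2K_C$ is very ample, so a general pencil in $|2K_C|$ defines a simply branched cover $C\to\mathbb P^1$ of degree $d$. Identify $\Delta$ with a regular fibre, and join its base point to the branch values by disjoint paths.

The lift of each path through its ramification point is an arc in $\cS$, and the monodromy around the branch value is the half twist along this arc. The complement of the paths is a disc without branch values. So the arcs form a graph as in Lemma \ref{lem:generation}.

The half twist along one side of a triangle is conjugate to the half twist along a second side by a power of the half twist along the third. Hence Lemma \ref{lem:generation} applies to the set of $a\in\cS$ with $\tau_a\in\operatorname{im}\mu$. We conclude that $\operatorname{im}\mu=K$.

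Let $g=2$. Every $q\in\cQ$ is invariant under the hyperelliptic involution, which exchanges the four zeros in two pairs. It defines a mapping class $\iota_q$ of $(S,\Delta)$ which is locally constant in $q$. Let $a\in\cS$ join zeros from different pairs, so that $b=\iota_q(a)$ differs from $a$. A graded lift of $\tau_a^k$ takes $q$ to a point of $\cQ$ with involution $\tau_a^k\tau_b^{-k}\iota_q$. These mapping classes are pairwise distinct, because $\tau_a^m\neq\tau_b^m$ for $m\neq0$.
\end{proof}

\subsection{The fundamental group}
For a general line bundle of large degree on a fixed curve, the fundamental group of the discriminant complement is $K$; see \cite{DL,Shi}. We need this for the special line bundle $2K_C$ on a varying curve, and give a direct argument.

\begin{lem}\label{lem:family}
Let $B$ be a contractible complex manifold. Let $(C_b,L_b)_{b\in B}$ be a holomorphic family of smooth projective curves of genus $g$ with line bundles of degree at least $2g+5$. Let $U_b\subset|L_b|$ be the set of reduced divisors, and put $U_V=\bigcup_{b\in V}U_b$ for $V\subseteq B$. Then $\pi_1(U_b)\to\pi_1(U_B)$ is an isomorphism for all $b$.
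\end{lem}

\begin{proof}
Every effective divisor of degree at most $6$ imposes independent conditions on $|L_b|$. So the members of $|L_b|$ which contain a divisor of the form $4x$, $3x+2y$ or $2x+2y+2w$ form a set $N_b$ of codimension at least $3$.

Away from $N_b$, the linear system deforms the multiple points of its members versally. There the discriminant has three strata, given by one double point, two double points and one triple point, and it is locally trivial along them and over $B$.

Call a plane $H\subset|L_b|$ \emph{good} if it avoids $N_b$ and is transverse to these strata. This condition is open in $(b,H)$, and for fixed $b$ the good planes form a non-empty Zariski open set. By Thom's isotopy lemma, the spaces $H\cap U_b$ form a locally trivial family over the good pairs $(b,H)$. Zariski's hyperplane theorem \cite{HL} says that $\pi_1(H\cap U_b)\to\pi_1(U_b)$ is an isomorphism for a general plane. So this holds for all good planes.

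Over a small ball $V\subseteq B$, choose a holomorphic family of good planes $H_b$, and put $Y_V=\bigcup_{b\in V}(H_b\cap U_b)$. This is a trivial bundle over $V$. A covering space of $Y_V$ extends uniquely over each fibre $U_b$, by transport along paths which start in $H_b\cap U_b$.

Since $U_V\to V$ is a submersion, each such path, and each homotopy of such paths, can be moved to all nearby fibres. So the extensions form a covering space of $U_V$, and every covering space of $U_V$ arises in this way. Thus, for each $b\in V$, restriction is an equivalence from the covering spaces of $U_V$ to those of $U_b$.

This shows that the stack on $B$ which sends $V$ to the category of covering spaces of $U_V$ is locally constant. As $B$ is contractible, it is constant. So $U_B$ and $U_b$ have the same covering spaces.
\end{proof}

\begin{thm}\label{thm:simply}
If $g\geq5$, then $\cQ$ is simply connected.
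\end{thm}

\begin{proof}
We have $d=4g-4\geq2g+5$. Fix $C\in\mathcal T_g$, and let $U_0$ be the set of reduced divisors in $|2K_C|$. Lemma \ref{lem:family} with $B=\mathcal T_g$ gives $\pi_1(U_0)\cong\pi_1(P)$.

Now let $B$ be the universal cover of $\Pic^d(C)$. Then $U_B$ is a covering space of the configuration space of $d$ points on $C$. So by Lemma \ref{lem:family}, $\pi_1(U_0)$ injects into $\Br$. Hence $\mu$ is injective, and the claim follows from \eqref{eq:monodromy}.
\end{proof}

\noindent This completes the proof of Theorem \ref{C}. By Theorem \ref{thm:geometrisation}, the action of $G/G^0$ on $\Stab(\cC)$ is the action of $\MCG_{\gr}$ on $\cQ$, whose quotient is $Q_g$. Corollary \ref{D} follows.

\end{document}
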